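# Growing Extended Laughlin States in Polylogarithmic Time: A Parallel Patchwork Construction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Laughlin states of several atoms can be assembled from small patches [Palm et al., Phys. Rev. Research (2024)], but at fixed preparation time the fidelity falls exponentially with the number of patches. Here, we construct a patchwork scheme with a proven cost at every size. The target is the exact $\nu=1/2$ lattice Laughlin state of $N$ hard-core bosons on a square torus, at a small fixed flux per plaquette. Bosons and flux are fed into all patches of a connected liquid at once. With nearest-neighbor gates, measurements and classical feed-forward, the state is reached to error $\varepsilon$ in depth $\mathrm{polylog}(N/\varepsilon)$, without postselection. Without measurements, the depth is $O(\sqrt N)+\mathrm{polylog}(N/\varepsilon)$. No gap is assumed: we prove a size-independent gap along the whole path. The scheme also yields pairs of quasi-holes at arbitrary separation.

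## I. Introduction

A Laughlin state of two atoms has been realized in a quantum gas microscope [1]. To reach larger systems, Palm et al. proposed joining such states along their edges [2]. Their simulations give fidelities of about $0.8$ for ten atoms in a strip and $0.35$ for eight atoms in a square. They also show that the minimal gap and the fidelity decrease as patches are added. How the preparation time must grow with $N$ was left open.

Other proposals add bosons one at a time [3], pump them from a condensate [4], or sweep sequentially across the sample [5]. Circuits are known for thin-cylinder approximations [6,7] and for small systems [8]. Under local unitary dynamics, topological order takes a time proportional to the linear size to form [9]. Measurements can beat this bound, and fast circuits exist for chiral states built from free fermions [10,11]. These circuits do not produce the Laughlin wave function.

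Rigorous statements have become possible because the Laughlin parent Hamiltonians are now known to be gapped in a uniform field. This was shown for fermions in Refs. [12,13] and for bosons by Seidel and Tang [14]. A gap at the target does not, however, provide a path to it.

Here, we construct such a path. It enlarges a liquid without edges from within, doubling its side $O(\log N)$ times. Several ideas are borrowed:

- Repeated doubling is the "$s$-sourcery" program of Swingle and McGreevy [15].
- Adding a boson together with two flux quanta goes back to Read [16] and Grusdt et al. [3].
- Running local adiabatic steps in parallel follows Ge, Molnár and Cirac [17].
- Executing a renormalization circuit by teleportation follows Lu et al. [10].

Our contribution is an explicit doubling procedure for the exact Laughlin state, with a proof that each of its steps is gapped and local.

## II. Model

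Consider the torus $\mathbb C/\ell(\mathbb Z+i\mathbb Z)$, with distance $d$, pierced by $M$ flux quanta of mean density $B=M/\ell^2$. A smooth periodic real function $u$ describes inhomogeneities of the field. The lowest Landau level $\mathcal F$ is the $M$-dimensional space of functions

$$f=F e^{-\phi/2},\qquad \phi(z)=\pi B|z|^2+u(z),\qquad F\ \text{entire},\tag{1}$$

that obey $f(z+\omega)=e^{i\theta_\omega+i\pi B\,\mathrm{Im}(\bar\omega z)}f(z)$ for $\omega=\ell,i\ell$.

Place a square grid of spacing $a$ on the torus. Divide the torus into cells, each containing one *active* site $x$, and let $m_x$ be the area of its cell. Inactive sites have $m_x=0$. We identify $f$ with the vector $e^{i\varphi_x}\sqrt{m_x}f(x)$, where the site phases $\varphi_x$ are a gauge choice, and use the lattice inner product. We call all these data a *band*.

Let $P$ project onto $\mathcal F$ and let $Q=1-P$. We study hard-core bosons with

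$$\hat{\mathcal H}=\sum_{x,x'}Q_{xx'}\hat b_x^\dagger\hat b_{x'}=\sum_x\hat q_x^\dagger\hat q_x,\qquad \hat q_x=\sum_{x'}Q_{xx'}\hat b_{x'}.\tag{2}$$

For $u=0$ with all sites active, $P$ projects onto the flat band of the Kapit–Mueller model [18].

A *zero mode* is a symmetric function in $\mathcal F^{\otimes N}$ that vanishes whenever two coordinates coincide. For $M=2N$ the zero modes form the Laughlin doublet $\mathcal Z$ [19],

$$\Psi=\Theta\Big(\sum_i z_i\Big)\prod_{i<j}\sigma(z_i-z_j)^2\prod_i e^{-\phi(z_i)/2}.\tag{3}$$

Here $\sigma$ is the Weierstrass function, and $\Theta$ ranges over a two-dimensional space of theta functions. For $M=2N-1$ and $N\ge2$ there is no zero mode. Otherwise, attaching one flux quantum at a point $y$ would give a state (3) that vanishes identically at $z_1=y$.

Our target has $u=0$, $B=1$, arbitrary $\theta_\omega$, and all sites active with equal cells. Its flux per plaquette is $\alpha=a^2$, and $N=\ell^2/2$. The hardware is a planar square array of $O(N)$ sites with $O(1)$ qubits each, into which the torus is folded.

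**Theorem.** *Fix a sufficiently small $a=2^{-k}$. There are constants $C,p$ such that the following holds for every sufficiently large power of two $\ell$ and every $0<\varepsilon<1/2$. Starting from a product state, a state within norm distance $\varepsilon$ of the Laughlin doublet can be prepared*

*(a) in depth $C\log^p(N/\varepsilon)$, using nearest-neighbor gates, single-qubit measurements and classical feed-forward, for every measurement record;*

*(b) in depth $C\sqrt N+C\log^p(N/\varepsilon)$, using nearest-neighbor gates alone.*

As usual, classical processing is not counted in the depth.

The path passes through inhomogeneous bands. We call a band *admissible* if its cells have diameter at most $3a$ and area at least $a^2$, and

$$\tfrac14\le B\le1,\qquad \ell\ge\ell_0,\qquad a\le a_0,\qquad |\nabla^2u|\le\delta .\tag{4}$$

Here $\nabla^2u$ is the Hessian matrix. Neither $u$ nor its gradient has to be small. Let $K$ be the reproducing kernel of $\mathcal F$, so that $|P_{xx'}|=\sqrt{m_xm_{x'}}\,|K(x,x')|$.

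**Proposition 1.** *There are universal $\delta,a_0,\ell_0,c,C>0$ such that every admissible band has these properties.*

*(i) $|K(z,w)|\le Ce^{-d(z,w)}$ and $K(z,z)\ge c$.*

*(ii) At every particle number, the kernel of $\hat{\mathcal H}$ consists of the zero modes. All other eigenvalues are at least $\Delta=ca^2$.*

The proof is in Appendices A–C. We also need the density bound

$$\langle\hat n_x\rangle\le P_{xx}\le\tfrac16\tag{5}$$

for normalized zero modes. Within the band, $\hat b_x$ is $\sqrt{P_{xx}}$ times the annihilator of a normalized orbital. This orbital holds at most one boson, because $\hat b_x^2\Psi=0$. The second inequality follows from (i) for small $a_0$.

In the main text, $c$ and $C$ may depend on $a$, but never on $\ell$, $N$ or $\varepsilon$.

## III. Coupling Two Bands: A Single Local Move

We first convert the Laughlin state of one band into that of a slightly different band.

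Fix a large radius $r_0$ and take $\ell_0\ge10r_0$. Let $h$ be a fixed smooth increasing profile in $d(z,0)/r_0$, equal to this ratio below $1/2$ and to $1$ above $1$. Define

$$G(z)=\log|\sigma(z)|^2-\pi|z|^2/\ell^2-\log h(z)^2 .$$

This is the torus Green function with its singularity smoothed. It is smooth and periodic, and

$$|\nabla^2G(z)|\le C_0\,[r_0+d(z,0)]^{-2}\tag{6}$$

with a universal $C_0$. Write $h_y$ and $G_y$ for the translates centered at $y$.

Suppose $f\in\mathcal F$ vanishes at $y$. Dividing $F$ by $\sigma(z-y)e^{\pi\bar yz/\ell^2}$ shows that $f/h_y$ is, up to a gauge phase, a function (1) with data $(M-1,\,u-G_y)$. All such functions arise in this way.

We use two moves from a band with $M=2N$ to a primed band. Both bands must be admissible, and each move is centered at a site $y$.

- **Reweighting.** Here $M'=M$ and $|u'-u|\le1$. The function $u$ and the cells change only within distance $r_0$ of $y$. At most three sites become inactive, and none becomes active.
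- **Extraction.** Here $M'=M-2$ and $u'=u-2G_y$. Site $y$ becomes inactive, and its cell is joined to a neighboring one.

Let $\hat\Gamma(T)$ apply a one-particle matrix $T$ to every boson. For diagonal $g$ this is $\hat\Gamma(g)=\prod_xg_x^{\hat n_x}$. To the two moves we associate, respectively,

$$\begin{aligned}\hat O&=\hat\Gamma(g), & g_x&=\sqrt{m_x'/m_x}\;e^{-[u'(x)-u(x)]/2},\\ \hat O&=\hat\Gamma(g)\,\hat b_y, & g_x&=\sqrt{m_x'/m_x}\;h_y(x)^{-2}.\end{aligned}\tag{7}$$

We set $g_x=0$ on sites that become inactive, and $g_x=1$ on sites that already were. Gauge phases are absorbed into $\varphi_x'$. Thus $\hat O$ acts on a bounded number of sites, and $\|\hat O\|\le C$.

### A. Static Properties

**Lemma 2.** *For both moves, $\hat O$ maps $\mathcal Z$ onto $\mathcal Z'$, and*

$$\|\hat O\Psi\|\ge c\|\Psi\|\qquad(\Psi\in\mathcal Z),\tag{8}$$

$$|(P-P')_{xx'}|\le Ce^{-[d(x,y)+d(x',y)]/2}.\tag{9}$$

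*Proof.* For a reweighting, $\hat O$ changes only the one-particle factors in (3). By (5), the deactivated sites are all empty with probability at least $1/2$. This gives (8).

For an extraction, $\hat b_y\Psi$ has a double zero at $y$ in each remaining coordinate. Dividing by $h_y^2$ therefore gives an element of $\mathcal Z'$. To obtain (8), we must bound $\|\hat b_y\Psi\|$ from below for normalized $\Psi$.

Introduce a third band with the primed cells and data $(M-1,\,u-G_y)$, marked by a double prime. It is admissible because $u-G_y=(u+u')/2$. Let $g_1$ be the matrix $g$ with $h_y^{-1}$ in place of $h_y^{-2}$, and put $\Xi=\hat\Gamma(g_1)\Psi$. Then $\|\Xi\|\ge c$ by (5).

The matrix $Q''g_1$ annihilates every $f\in\mathcal F$ with $f(y)=0$. Hence $Pg_1Q''g_1P\le C\,P|y\rangle\langle y|P$. Moving $\hat q''_x$ through $\hat\Gamma(g_1)$ gives

$$\langle\Xi|\hat{\mathcal H}''|\Xi\rangle\le C\sum_{x,x'}(Pg_1Q''g_1P)_{xx'}\langle\Psi|\hat b_x^\dagger\hat b_{x'}|\Psi\rangle\le C\|\hat b_y\Psi\|^2 .$$

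But $\Xi$ has $N$ bosons in $2N-1$ flux quanta, where no zero mode exists. The left side is therefore at least $\Delta\|\Xi\|^2$, which proves (8). Both doublets have dimension two, so $\hat O$ is onto.

For (9), consider a reweighting first. Then

$$P'=gPT^{-1}Pg,\qquad T=Pg^2P,$$

and $T\ge c$ on $\mathcal F$ by (5). For $d(x,y)>r_0$, put $v=P|x\rangle$. Proposition 1(i) bounds both $\|(g-1)v\|$ and $\|Tv-v\|$ by $Ce^{-d(x,y)}$. Thus

$$\|(P'-P)|x\rangle\|\le Ce^{-d(x,y)}.$$

For nearer $x$ this is trivial. Hermiticity then gives (9).

For an extraction, pass through the double-primed band. Each of the two steps first removes the normalized orbital proportional to $K(\cdot,y)$ of the current band, which is exponentially localized by Proposition 1(i). It then multiplies by a local diagonal matrix, to which the preceding argument applies. ∎

We couple the two bands through one auxiliary qubit, in the manner of a Feynman–Kitaev clock [20]:

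$$\begin{aligned}\hat{\mathcal H}(\xi)&=\hat{\mathcal H}\otimes|1\rangle\langle1|+\hat{\mathcal H}'\otimes|0\rangle\langle0|+\hat W^\dagger\hat W,\\ \hat W&=\sin\xi\;\hat O\otimes\langle1|-\cos\xi\;\langle0| .\end{aligned}\tag{10}$$

We work in the invariant sector with $M/2$ bosons for $|1\rangle$ and $M'/2$ bosons for $|0\rangle$.

**Lemma 3.** *For $0\le\xi\le\pi/2$, the kernel of $\hat{\mathcal H}(\xi)$ is*

$$\{\cos\xi\,\Psi|1\rangle+\sin\xi\,\hat O\Psi|0\rangle:\ \Psi\in\mathcal Z\},$$

*and the gap above it is at least $c$.*

*Proof.* The kernel follows from Proposition 1 and Lemma 2. Let a vector $X$ have energy $E$, and let $Y$ be its projection onto $\mathcal Z|1\rangle\oplus\mathcal Z'|0\rangle$. Then $\|X-Y\|^2\le E/\Delta$, so $\|\hat WY\|^2\le CE$.

On this subspace, $\hat W$ is a map $W$ into $\mathcal Z'$. With $O$ the restriction of $\hat O$ to $\mathcal Z$, Eq. (8) gives

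$$WW^\dagger=\sin^2\!\xi\;OO^\dagger+\cos^2\!\xi\ge c .$$

Hence $Y$, and therefore $X$, lies within distance $C\sqrt E$ of the kernel. ∎

### B. Time-Evolution

Ramp $\xi$ between $0$ and $\pi/2$, in either direction, over a time $\tau$. We use the profile $e^{-1/s}/(e^{-1/s}+e^{-1/(1-s)})$ with $s=t/\tau$. Two standard results apply.

*Adiabatic theorem* [21,17]. Suppose all $s$-derivatives of a Hamiltonian vanish at both ends, and the $k$th derivative has norm at most $C^k(k!)^2$ for $k\ge1$. Suppose also that its kernel has constant dimension and is separated by a gap $c$. Then the evolution maps the initial kernel into the final one up to an error $C'e^{-\tau^\mu}$. The constants $C',\mu>0$ depend only on these bounds.

*Lieb–Robinson bound* [22]. Consider a qubit Hamiltonian with exponentially decaying interactions. Drop all terms not contained in a disk $D$ of radius $R/3$. The evolution of a bounded local operator at the center then changes by at most $Ce^{v|t|-cR}$, for some velocity $v$.

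The first result applies by Lemma 3, since only the local term $\hat W^\dagger\hat W$ varies. The second applies by Proposition 1(i) and (9).

Let $\hat U(\tau,t)$ be the propagator of the ramp and $\hat{\mathcal H}_{\rm in}$ its initial Hamiltonian. The operator $\hat Y(t)=\hat U(\tau,t)e^{i(\tau-t)\hat{\mathcal H}_{\rm in}}$ satisfies $\hat Y(\tau)=1$ and

$$\partial_t\hat Y=i\hat Y\,e^{-i(\tau-t)\hat{\mathcal H}_{\rm in}}\big[\hat{\mathcal H}(\xi(t))-\hat{\mathcal H}_{\rm in}\big]e^{i(\tau-t)\hat{\mathcal H}_{\rm in}} .$$

The bracket is local. Let $\hat Y_D$ be the operator $\hat Y(0)$ built only from terms inside the disk $D$ around $y$. Integrating the Lieb–Robinson bound gives $\|\hat Y(0)-\hat Y_D\|\le C\tau e^{v\tau-cR}$.

On the initial kernel, $\hat Y(0)$ acts as $\hat U(\tau,0)$. The unitary $\hat Y_D$ therefore carries one doublet into the other with error

$$\varepsilon_1\le Ce^{-\tau^\mu}+C\tau e^{v\tau-cR}.\tag{11}$$

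It acts only inside $D$ and takes a time $2\tau$. Up to the same error, the auxiliary qubit ends in a known state and can be reused.

## IV. Large Square: Growing All Patches at Once

We now combine moves to double the side of the torus. After lengths are multiplied by two, the target state of side $\ell/2$ becomes a Laughlin state of side $\ell$. It has $B=1/4$, $u=0$, and active sites spaced by $2a$. We must activate the remaining sites and raise $B$ to $1$.

Let $R$ be a power of two and tile the torus with $R\times R$ patches. A *parallel step* performs one move at the same position in every patch. The disks $D$ of these moves are disjoint. While $\ell\le R$, we use the whole torus as a single patch, replace $R$ by $\ell$ in the schedule, and do not truncate.

Order the moves of a parallel step arbitrarily. Build each $\hat Y_D$ from the two bands that precede and follow it in this order. These unitaries have disjoint supports, so they can run simultaneously, and their errors add. It remains to check that all intermediate bands are admissible.

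### A. Static Properties

*Activating sites.* A reversed reweighting splits a $2a\times2a$ cell into four. All sites are active after $O(R^2)$ parallel steps.

*Inserting bosons.* In each patch, deactivate the central site $y$ by a reweighting, and then perform a reversed extraction. This restores the site and adds one boson and two flux quanta. It also adds $2G_y$ to $u$. By (6), after any subset of these insertions,

$$|\nabla^2u|\le2C_0\sum_y[r_0+d(z,y)]^{-2}\le C_1\Big(\frac1{r_0^2}+\frac{\log\ell}{R^2}\Big),\tag{12}$$

with a universal $C_1$. We choose $r_0$, $\ell_0$ and $R$ so that this is at most $\delta/2$.

*Spreading the flux.* Suppose $u_0$ and $u_1$ have Hessians bounded by $\delta/2$. Suppose also that $w=u_1-u_0$ obeys $|w|,|\nabla w|\le\Lambda$, with $\Lambda\ge1$. Take a smooth partition of unity $\rho_k$, made of translates of one function supported in a unit disk. Add the pieces $\rho_kw/n$ one after another, in $n$ passes. Every intermediate function has the form

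$$u_0+\frac jn\,w+\frac1n\sum_{k\in S}\rho_k w ,\qquad 0\le j<n.$$

Its Hessian is at most $\delta/2+C\Lambda/n$. For $n$ a sufficiently large multiple of $\Lambda$, all bands are admissible and each addition is a reweighting. Thus $u_0$ and $u_1$ are connected by $O(\Lambda R^2)$ parallel steps.

After a full set of insertions, $u=2\sum_yG_y$ has period $R$. We subtract its mean, which affects only normalization. Periodicity and (12) then give $|u|,|\nabla u|\le CR^2$. We can therefore return to $u=0$ in $O(R^4)$ parallel steps.

One round of insertion and spreading raises $B$ by $2/R^2$. After $3R^2/8$ rounds we have $B=1$. A doubling thus takes $O(R^6)$ parallel steps.

### B. Time-Evolution

We start from a Laughlin state on a torus of fixed size, which takes constant depth to prepare. Its boundary and site phases are fixed by reading the schedule backward from the target. The $O(\log N)$ doublings require $O(R^6\log N)$ parallel steps, each with at most $N$ moves.

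Choose $\tau$ as a sufficiently large power of $\log(N/\varepsilon)$, and $R$ as a sufficiently large constant multiple of $\tau$. Then the right side of (12) is at most $\delta/2$, and the errors (11) sum to less than $\varepsilon/2$.

Each $\hat Y_D$ evolves $O(R^2)$ qubits for a time $2\tau$ under a Hamiltonian with $\mathrm{poly}(R)$ bounded few-body terms. The truncated Dyson series [23] implements it to error $\varepsilon'$ with $\mathrm{poly}(R,\tau,\log(1/\varepsilon'))$ gates. It needs $\mathrm{polylog}(R\tau/\varepsilon')$ work qubits, which fit inside the patch. Routing within the patch costs another polynomial factor in $R$.

We take $\varepsilon'$ equal to $\varepsilon/2$ divided by the number of moves. The entire procedure then has depth $\mathrm{polylog}(N/\varepsilon)$, with gates between neighbors of the *current* grid. It remains to place these grids in the array.

*Proof of Theorem (a).* Spread the current grid evenly over the whole array. Each gate then connects the ends of a straight segment, and different segments share no bond. Create Bell pairs on the bonds of each segment and perform Bell measurements at its interior sites. After a Pauli correction, the ends share a Bell pair. Two such pairs teleport one qubit to its partner and back. Every gate layer therefore takes constant depth, whatever the outcomes [10]. ∎

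*Proof of Theorem (b).* Keep the current folded grid on adjacent sites in one corner. Before each doubling, dilate it by swaps along rows and then along columns. This takes a depth proportional to its side. The sides form a geometric series with sum $O(\ell/a)=O(\sqrt N)$. ∎

The circuit maps the seed doublet isometrically to a space close to the target doublet. Every state of the target doublet is therefore approximated by the output for some seed.

### C. Growing a Quasi-Hole State

To pin quasi-holes at two distinct sites $y_1,y_2$, first grow the Laughlin state. Perform an extraction at $y_1$ and reactivate that site, so that $u=-2G_{y_1}$.

Next, spread the flux until $u=-G_{y_1}-G_{y_2}$. The difference of these two functions is $O(\log\ell)$ and has a bounded gradient. This step therefore also takes polylogarithmic depth in setting (a).

Finally, apply $\hat\Gamma(h_{y_1}h_{y_2})$. By Sec. III, the result is, up to known site phases, a zero mode in the uniform field that vanishes whenever a coordinate equals $y_1$ or $y_2$. This is Laughlin's two-quasi-hole state.

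The last operator is a product of contractions on a bounded number of sites, so a local measurement can implement it. By (5), its success probability is bounded below independently of $N$ and of the separation. Success is heralded, and $O(\log(1/\varepsilon))$ attempts reduce the failure probability to $\varepsilon$.

## V. Benchmark: Earlier Protocols

The table compares how the schemes scale. Their models and control resources differ, so it does not rank their performance in a given experiment.

| Scheme | Cost at large $N$ | Status for the Laughlin state |
|---|---|---|
| Joining patches [2] | Fidelity decays exponentially at fixed time | Numerical, $N\le10$ |
| Adding bosons one by one [3] | $N$ successive cycles | Estimates and numerics |
| Sequential sweep [5] | At least linear in the side | Coupled-wire argument |
| Orbital-chain circuits [6,7] | Depth $O(N)$ | Thin-cylinder approximation |
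| This work, unitary | $O(\sqrt N)+\mathrm{polylog}(N/\varepsilon)$ | Proved |
| This work, with measurements | $\mathrm{polylog}(N/\varepsilon)$ | Proved |

To our knowledge, no polylogarithmic bound was previously known for the two-dimensional Laughlin wave function. In the unitary version, the only cost that grows as a power of $N$ is the transport of qubits. It has the light-cone scaling expected for topological order [9], although we do not prove a lower bound here.

## VI. Conclusion and Outlook

We have shown that the exact $\nu=1/2$ lattice Laughlin state can be grown in polylogarithmic depth. The liquid never acquires an edge, and a size-independent gap protects every move. The same gap guarantees a nonzero amplitude for inserting a boson at any chosen site.

The result is asymptotic, and its constants are large. It uses a flat band at small flux, periodic boundaries and programmable local control. It does not cover the nearest-neighbor Hofstadter model at $\alpha\approx1/4$ with open boundaries studied in Ref. [2]. Extending it to that setting, and replacing the moves by a smooth global ramp, are natural next steps.

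## Appendix A: One-Particle Estimates

Constants in the appendices are universal. Put $\eta=\delta+a+1/\ell$. We use the method of approximate reproducing kernels [24].

Expand $\phi$ about a point $o$:

$$\phi(z)=2\,\mathrm{Re}\,\lambda_o(z)+\pi B|z-o|^2+u_o(z),\qquad\lambda_o(z)=\tfrac12\phi(o)+\partial\phi(o)(z-o).$$

Here $|u_o|\le\delta|z-o|^2/2$ and $|\nabla u_o|\le\delta|z-o|$.

Cauchy's estimate for the entire function $Fe^{-\lambda_o}$ bounds the gradient of $|f|^2$ at $o$ by $C\int_{|z-o|<1}|f|^2$. Summing over cells gives the sampling inequality

$$\Big|\sum_xm_x|f(x)|^2-\int|f|^2\Big|\le Ca\int|f|^2 .\tag{A1}$$

In particular, restriction to the lattice is injective. The same proof works for vector-valued $f$ and for the weight $2\phi$.

Define the Gaussian orbital $k_o=Be^{\lambda_o-\phi/2}$. The sum $k_o^{\rm per}$ of its magnetic translates belongs to $\mathcal F$. The mean-value property of $Fe^{-\lambda_z}$ gives

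$$f(z)=\int_{\mathbb C}\mathcal M(z,w)f(w)\,d^2w,\qquad\mathcal M(z,w)=\overline{k_z(w)}\,e^{u_z(w)} .$$

Applying this identity twice, we find for $f\in\mathcal F$

$$f(z)-\langle k_z^{\rm per},f\rangle=\int_{\mathbb C}\mathcal E(z,w)f(w)\,d^2w,\tag{A2}$$

$$\mathcal E(z,w)=\int_{\mathbb C}\mathcal M(z,x)\mathcal M(x,w)\,d^2x-\sum_xm_x\overline{k_z(x)}\,\mathcal M(x,w).$$

The sum runs over the periodically continued lattice.

The integrand has Gaussian decay in $|x-z|$ and $|x-w|$. Its logarithmic derivative in $x$, including the phase, is at most $C(|x-z|+|x-w|)$, because only differences of $\partial\phi$ and its derivatives occur. The Riemann sum therefore causes an error $O(a)$, and the factor $e^{u_z}$ an error $O(\delta)$. Hence $|\mathcal E(z,w)|\le C\eta e^{-2|z-w|}$.

Take $f=K(\cdot,w)$ in (A2), so that the inner product equals $\overline{k_z^{\rm per}(w)}$. The number $K_*=\sup_ze^{d(z,w)}|K(z,w)|$ then obeys $K_*\le C+C\eta K_*$, so it is bounded for small $\eta$. Using (A2) once more gives

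$$|K(z,w)-\overline{k_z(w)}|\le C\eta\,e^{-|z-w|}\qquad(|z-w|\le\ell/3).\tag{A3}$$

Since $k_z(z)=B$, this proves Proposition 1(i).

## Appendix B: The Planar Inequality

This appendix restates a result of Seidel and Tang [14]. For completeness, we derive it from their two families of inequalities, with our own coefficients and a weaker constant.

Consider the planar lowest Landau level at $B=1$, with kernel $K_0$ and field $\hat\psi$. Put $\hat A(x)=\hat\psi(x)^2$. Then $\hat V=\int\hat A^\dagger\hat A$ is the sum of pair projectors onto relative angular momentum zero. Two bosons in the same coherent state lie in this channel, and $n\le1+\binom n2$. Hence

$$\hat\psi^\dagger(x)\hat\psi(x)\le1+\hat V .\tag{B1}$$

Let $g(x)$ describe a tagged pair in this channel at position $x$, with values in the Fock space of the other bosons, called spectators. Let $S_q$ be the sum over spectators of the projector onto angular momentum $q$ relative to the pair. We show that, for every such $g$,

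$$1+\mathcal T+\tfrac32S_1+\tfrac5{24}\hat V\ge\tfrac1{168},\qquad\mathcal T=2\sum_q(-\tfrac12)^qS_q ,\tag{B2}$$

where $\hat V$ acts on the spectators.

*First family.* Give the pair $(z_1,z_2)$ relative angular momentum $j$. The identity plus all transpositions of $z_2$ with a spectator is proportional to a symmetrizer, so it is nonnegative.

Use the coordinates $v=(z_1-z_2)/\sqrt2$ and $w=(2z_i-z_1-z_2)/\sqrt6$. A transposition maps them to $(v-\sqrt3w)/2$ and $-(\sqrt3v+w)/2$. Its diagonal elements $\kappa_{jq}$ on $v^jw^q$ therefore satisfy

$$1+\sum_q\kappa_{jq}S_q\ge0,\qquad\sum_q\kappa_{jq}s^q=\frac2{2+s}\Big(\frac{1+2s}{2+s}\Big)^j .\tag{B3}$$

In particular, $\kappa_{0q}=(-1/2)^q$.

*Second family.* Multiply (B1) for the spectators by the projector onto the oscillator state of the pair with nine quanta, centered at $x$. Integrate over $x$. Each quantum enters $w$ with probability $1/3$, and the ratio of the two- and three-particle center-of-mass measures is $2/3$. Thus

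$$\frac23\sum_q\binom9q\frac{2^{9-q}}{3^9}\,S_q\le1+\hat V .\tag{B4}$$

*Combination.* Put

$$y_j=\frac{(j-1)(j-7)(j^2-64)}{224\cdot2^j}.$$

Then $y_0=-2$, and $y_j\ge0$ for $j\ge1$. The numerator equals $-448+448\binom j1-148\binom j2-12\binom j3+24\binom j4$. Equation (B3) gives

$$\sum_{j,q}\tfrac34\,2^{-j}\binom jk\kappa_{jq}s^q=\Big(\frac{1+2s}3\Big)^k ,$$

and consequently

$$\sum_{j,q}y_j\kappa_{jq}s^q=\frac{-1064+785s-216s^2+20s^3+16s^4}{567}.$$

Setting $s=1$ shows that $\sum_{j\ge1}y_j=11/14$. Summing the inequalities (B3) over $j\ge1$ with these weights gives

$$\mathcal T\ge-\tfrac{11}{14}-\tfrac1{567}\,(785S_1+20S_3+16S_4).$$

The coefficients of $S_3$ and $S_4$ in (B4) are $3584/19683$ and $2688/19683$. Multiplied by $5/24$, they exceed $20/567$ and $16/567$. Since $785/567<3/2$ and $1-\frac{11}{14}-\frac5{24}=\frac1{168}$, Eq. (B2) follows.

We will need two terms of (B2) in position space:

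$$\langle g,(1+\mathcal T)g\rangle=\iint\big\langle g(x),[\hat A(x),\hat A^\dagger(y)]\,g(y)\big\rangle,\tag{B5}$$

$$\langle g,S_1g\rangle=\mathrm{const}\int\big\|2(\nabla\hat\psi)(w)\,g(w)-\hat\psi(w)\,(\nabla g)(w)\big\|^2d^2w .\tag{B6}$$

In (B5), the pair is either annihilated again or one of its two members is exchanged with a spectator. In (B6), $\nabla$ is the covariant holomorphic derivative, and the integrand extracts the term linear in the relative coordinate. It vanishes when $g=\hat A\Psi$.

## Appendix C: Size Independence of the Many-Body Gap

We prove Proposition 1(ii). The use of a loss channel to transfer a gap is taken from Liu and Zhu [25]. Their fermionic estimate requires a nearly constant change of orbital norms. Our $u$ can be arbitrarily large, so we first localize the planar inequality.

In any band, let $\hat\psi(z)$ be the field that evaluates wave functions at $z$, and define $\hat A$ and $\hat V$ as above. Then

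$$\hat C(x,y):=[\hat A(x),\hat A^\dagger(y)]=2K(x,y)^2+4K(x,y)\,\hat\psi^\dagger(y)\hat\psi(x),$$

$$\hat V^2=\iint\hat A^\dagger(x)\hat C(x,y)\hat A(y)+\hat V_4,\qquad\hat V_4=\int\hat A^\dagger\hat V\hat A\ge0 .\tag{C1}$$

For a given state, write $\mathcal N(x)=\langle\hat A^\dagger(x)(1+\hat V)\hat A(x)\rangle$.

*Step 1: Localization in the plane.* Let $\chi$ be a smooth real cutoff, and put

$$X(x)=\int e^{-|x-w|}|\chi(x)-\chi(w)|^2d^2w .$$

Let $\Pi$ be the projector with kernel $2K_0^2$. Set $g_0=\hat A\Psi$ and $g=\Pi\chi g_0$. Since $\Pi g_0=g_0$, for each fixed $w$ we have

$$g-\chi(w)g_0=\Pi\big[(\chi-\chi(w))g_0\big].$$

Consider the value and the covariant derivative of this function at $w$. By Gaussian decay and the Cauchy–Schwarz inequality, their squared norms, weighted by $1+\hat V$, are at most

$$C\int e^{-|x-w|}|\chi(x)-\chi(w)|^2\mathcal N(x)\,d^2x .$$

By the reproducing formula, (B1) also holds for $\nabla\hat\psi$, up to a constant. The integrand of (B6) vanishes for $g_0$. Therefore both $\langle g,S_1g\rangle$ and $\|g-\chi g_0\|^2$ are at most $C\int X\mathcal N$.

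We also have $\|g\|^2=\|\chi g_0\|^2-\|g-\chi g_0\|^2$ and $\langle g,\hat Vg\rangle\le\langle\chi g_0,\hat V\chi g_0\rangle$. The kernel $\hat C$ is unchanged by $\Pi$ on either side. Equations (B2) and (B5) now give

$$\iint\chi(x)\chi(y)\langle\hat A^\dagger(x)\hat C(x,y)\hat A(y)\rangle+\tfrac5{24}\int\chi^2\langle\hat A^\dagger\hat V\hat A\rangle+C\int X\mathcal N\ge\tfrac1{168}\int\chi^2\langle\hat A^\dagger\hat A\rangle.\tag{C2}$$

Every term is normal ordered, and the inequality extends to mixed states.

*Step 2: Transfer to the torus.* Rescale lengths so that $B=1-\gamma$ with small $\gamma>0$. This changes $\delta$, $a$ and $\ell$ by bounded factors. Assume $\delta\le\gamma$, and define

$$\zeta_o(z)=\sqrt{1-\gamma}\;e^{\phi/2-\lambda_o-\pi|z-o|^2/2},\qquad|\zeta_o|^2=(1-\gamma)e^{u_o-\pi\gamma|z-o|^2}.$$

Multiplication by $\zeta_o$ is a map $J$ from $\mathcal F$ into the planar lowest Landau level centered at $o$. For large $\ell$, the sum of $|\zeta_o|^2$ over periodic images is at most $1-\gamma/2$. By (A1), $J$ is then a contraction for small $a$.

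Apply the isometry $f\mapsto Jf\oplus(1-J^\dagger J)^{1/2}f$ to every boson and trace out the second summand. This produces a planar state. Its normal-ordered correlations are those of the torus state, with each field $\hat\psi(z)$ multiplied by $\zeta_o(z)$.

Under this substitution, the planar $\hat V$ becomes an operator bounded by the torus $\hat V$. In particular, (B1) at $x=o$ gives $\hat\psi^\dagger(o)\hat\psi(o)\le2(1+\hat V)$ on the torus. Since $o$ is arbitrary,

$$|\langle\hat A^\dagger(x)\hat A(y)\rangle|+|\langle\hat A^\dagger(x)\hat\psi^\dagger(y)\hat\psi(x)\hat A(y)\rangle|\le C[\mathcal N(x)+\mathcal N(y)].\tag{C3}$$

Choose $\chi=\chi_o(x)=r^{-1}\tilde\chi((x-o)/r)$ with $1\le r\le\ell/6$. Here $\tilde\chi$ is supported in the unit disk and $\int\tilde\chi^2=1$. On the support of $\chi_o$, we have $|\zeta_o|^2=1+O(\gamma r^2)$. Up to such factors, the substitution replaces the planar kernel in (C2) by

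$$\overline{\zeta_o(x)}\,K_0(x-o,y-o)\,\zeta_o(y)=\overline{k_x(y)}\,[1+O(\gamma r^2)].$$

This equality follows by inserting $\partial\phi(x)=\partial\phi(o)+\pi B\,\overline{(x-o)}+O(\delta r)$ into $k_x$. By (A3), the result differs from $K(x,y)$ by at most $C(\gamma r^2+\eta)e^{-|x-y|}$.

*Step 3: Averaging.* Integrate the center $o$ over the torus. We have

$$\int\chi_o(x)^2d^2o=1,\qquad\int X_o(x)\,d^2o\le\frac C{r^2},\qquad\Big|1-\int\chi_o(x)\chi_o(y)\,d^2o\Big|\le\frac{C\,d(x,y)}r .$$

All errors are controlled by (C3), the decay of $K$, and $\int\mathcal N=\langle\hat V+\hat V_4\rangle$. With (C1) we obtain

$$\hat V^2-\tfrac{19}{24}\hat V_4\ge\tfrac1{168}\hat V-C\,(r^{-1}+\gamma r^2+\eta)(\hat V+\hat V_4).$$

Choose $r$ large, then $\gamma$ small, and then $\delta$, $a_0$ and $1/\ell_0$ small. This gives, at every particle number,

$$\hat V^2\ge\hat V/200 .\tag{C4}$$

*Step 4: Hard-core bosons.* Let $\Psi$ be a hard-core state with $E=\sum_x\|\hat q_x\Psi\|^2$. View it in the full bosonic Fock space, and put $\Psi_0=\hat\Gamma(P)\Psi$. Since $E$ counts bosons outside the band, $\|\Psi-\Psi_0\|^2\le E$.

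Because $\hat b_x^2\Psi=0$,

$$\hat b_x^2\Psi_0=\hat\Gamma(P)(\hat b_x-\hat q_x)^2\Psi=\hat\Gamma(P)(\hat q_x-2\hat b_x)\,\hat q_x\Psi .$$

Annihilators preserve the hard-core subspace. On it, $\|\hat q_x\|\le\sum_{x'}|Q_{xx'}|\le C$. Hence $\|\hat b_x^2\Psi_0\|\le C\|\hat q_x\Psi\|$. Applying (A1) to $\hat A(z)\Psi_0$, which has weight $2\phi$, gives

$$\langle\Psi_0|\hat V|\Psi_0\rangle\le2\sum_{x\ \rm active}m_x^{-1}\|\hat b_x^2\Psi_0\|^2\le Ca^{-2}E .$$

By (C4), the squared distance of $\Psi$ from the zero modes is at most $Ca^{-2}E$. Conversely, every zero mode is hard-core and is annihilated by $\hat{\mathcal H}$. This proves Proposition 1(ii). ∎
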